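\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator\diver{div}
\DeclareMathOperator\vol{Vol}

\begin{document}
\title[Asymptotic Dirichlet problem for harmonic maps]{Asymptotic Dirichlet problem for harmonic maps from Cartan-Hadamard manifolds into arbitrary compact targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem at infinity for harmonic maps with no restriction on the size of the image or on the curvature of the target. Let $M$ be a Cartan-Hadamard manifold of dimension $n\ge3$ and let $N$ be a compact manifold. Assume that the curvature of $M$ is bounded from below or that $N$ is simply connected. Then every continuous map $\partial_\infty M\to N$ is the boundary value of an energy minimizing map, smooth outside a compact set, if and only if the asymptotic Dirichlet problem for harmonic functions is solvable on $M$. We also solve the problem for $p$-harmonic maps, for all $1<p<\infty$ under pinched negative curvature, and for $p<n$ under a curvature upper bound of order $-1/(r^2\log r)$. Earlier results for general continuous data relied on convexity in the target, typically on the data lying in a convex ball.
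\end{abstract}
\maketitle

\section{Introduction}\label{sec_intro}
This paper concerns harmonic and $p$-harmonic maps with prescribed values at infinity. The domain is a Cartan-Hadamard manifold $M$ of dimension $n\ge2$, that is, a complete simply connected manifold with sectional curvatures $K\le0$. Adding the sphere at infinity $\partial_\infty M$ gives a compactification $\bar M$ homeomorphic to a closed ball \cite{EO}. We write $r$ for the distance to a fixed point $o\in M$. The target $N$ is a compact connected Riemannian manifold of positive dimension and without boundary.

Let $1<p<\infty$. A map $u\in W^{1,p}_\loc(M;N)$ is \emph{$p$-minimizing} if
\[
\int_U|\nabla u|^p\le\int_U|\nabla v|^p
\]
for every bounded open set $U$ and every $v\in W^{1,p}(U;N)$ with the same boundary values as $u$. For $p=2$ we just say \emph{minimizing}. Given a continuous map $f\colon\partial_\infty M\to N$, a \emph{solution of the asymptotic Dirichlet problem} is a $p$-minimizing map $u$ that is continuous outside a compact subset of $M$ and satisfies
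\[
\lim_{x\to\xi}u(x)=f(\xi)\quad\text{for every }\xi\in\partial_\infty M.
\]
The exceptional compact set cannot be avoided, since $f$ need not be null-homotopic. By the interior regularity theory, a solution is $C^{1,\alpha}$ ($C^\infty$ if $p=2$) off a compact set of Hausdorff dimension at most $n-[p]-1$. This set is empty if $p\ge n$.

Let us review what is known. For harmonic \emph{functions} the problem was solved by Anderson \cite{And} and Sullivan \cite{Su} when $-b^2\le K\le-a^2<0$. Ballmann \cite{Ba} solved it on universal covers of compact rank one manifolds, and Hsu \cite{Hsu} allowed the curvature to be unbounded. Casteras, Holopainen, and Ripoll \cite[Corollary 6]{CHR} solved it for $n\ge3$ when
\begin{equation}\label{CHRcurv}
-\frac{(\log r)^{2\bar\varepsilon}}{r^2}\le K\le-\frac{1+\varepsilon}{r^2\log r}
\end{equation}
outside a compact set, where $\varepsilon>\bar\varepsilon>0$. For \emph{maps} the basic result is due to Aviles, Choi, and Micallef.

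\begin{theorem}\cite{ACM}\label{thmACM}
Suppose that $-b^2\le K\le-a^2<0$ on $M$ and that the sectional curvatures of $N$ are at most $k^2$. Let $B\subset N$ be a closed geodesic ball whose radius is smaller than $\pi/(2k)$ and than the injectivity radius at its center. Then every continuous map $\partial_\infty M\to B$ extends to a continuous map $\bar M\to B$ that is harmonic in $M$.
\end{theorem}

Other domains are treated in \cite{Ke} and \cite{STW}, again for maps of small image. There is also a large theory of unbounded harmonic maps into nonpositively curved targets; see for instance \cite{LT} and \cite{BH}. All these works use convex functions on the target, and such functions are not available on a large subset of a general $N$. The direct method does not apply either. On hyperbolic space, the radial extension of a nonconstant smooth map already has infinite $p$-energy when $p\le n-1$. To our knowledge it has remained open whether the ball can be removed from Theorem~\ref{thmACM}, even for maps from hyperbolic space into a round sphere. (Large data at infinity have been considered for a different problem, that of self-similar solutions of the harmonic map flow \cite{DL}.)

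Our aim is to remove the ball. The main results are the following two theorems. The first shows that the target creates no obstruction.

\begin{theorem}\label{thmharm}
Let $M$ be a Cartan-Hadamard manifold of dimension $n\ge3$. Assume that the sectional curvatures of $M$ are bounded from below or that $N$ is simply connected. Then the following are equivalent.
\begin{enumerate}
\item[(i)] Every continuous function on $\partial_\infty M$ has a continuous extension to $\bar M$ that is harmonic in $M$.
\item[(ii)] For every continuous $f\colon\partial_\infty M\to N$, the asymptotic Dirichlet problem with $p=2$ has a solution.
\end{enumerate}
The implication {\rm(ii)}$\Rightarrow${\rm(i)} holds for all $M$ and $N$.
\end{theorem}

\begin{theorem}\label{thmp}
Let $M$ be a Cartan-Hadamard manifold of dimension $n\ge2$ and let $1<p<\infty$. Assume one of the following.
\begin{enumerate}
\item[(A)] $-b^2\le K\le-a^2$ for some constants $b\ge a>0$.
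\item[(B)] $p<n$, and there are $\varepsilon>0$ and $c>2+2\varepsilon$ such that, outside a compact set,
\[
-\frac{(\log r)^{2\varepsilon}}{r^2}\le K\le-\frac{c}{r^2\log r}.
\]
\end{enumerate}
Let $f\colon\partial_\infty M\to N$ be continuous. If $p<n$, the asymptotic Dirichlet problem with data $f$ has a solution. If $p\ge n$, it has a solution if and only if $f$ is null-homotopic.
\end{theorem}

Combining Theorem~\ref{thmharm} with the scalar results quoted above, and with the regularity theorem of \cite{SU2}, we obtain:

\begin{corollary}
Let $n\ge3$ and $p=2$. The asymptotic Dirichlet problem has a solution for every $N$ and every continuous $f$ if $M$ has pinched negative curvature, or satisfies \eqref{CHRcurv}, or covers a compact rank one manifold. For simply connected $N$ the same is true if $-Ce^{(2-\delta)r}\le K\le-1$ with $\delta>0$. If $n=3$ and $N=\Sph^m$ with $m\ge3$, the solutions are smooth everywhere.
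\end{corollary}

The $n$-energy is conformally invariant, so Theorem~\ref{thmp} for hyperbolic space has a Euclidean consequence. For $n=2$ it extends Morrey's theorem \cite{Mo} from data of finite energy to continuous data.

\begin{corollary}
Every null-homotopic continuous map $\Sph^{n-1}\to N$ extends to a continuous map of the closed unit ball of $\R^n$ that is $n$-minimizing on compact subsets of the open ball. In particular, every contractible continuous loop in $N$ is the boundary value of a smooth harmonic disc.
\end{corollary}

Some hypothesis on $M$ is needed, whatever the target. By Theorem~\ref{thmharm}, (ii) fails for every $N$ on Ancona's manifold with $K\le-1$ \cite{Anc}. It also fails on March's rotationally symmetric manifolds with radial curvature $-c/(r^2\log r)$ for large $r$, where $c<1/2$ \cite{Ma}. Thus the order of decay in \eqref{CHRcurv} cannot be improved. We do not claim that the constant $2+2\varepsilon$ in (B) is optimal, and we make no claim of uniqueness. The implication (i)$\Rightarrow$(ii) is left open when the curvature is unbounded and $N$ is not simply connected.

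The method comes from \cite{CHR}, which builds on work of V\"ah\"akangas \cite{Va} and Cheng \cite{Ch}. No barriers are used there. A solution $u$ is compared with an extension $\theta$ of the data. A Caccioppoli inequality, a weighted Poincar\'e inequality, and Young's inequality bound the integral of $\varphi(|u-\theta|)^p$ for a function $\varphi$ that is infinitely flat at $0$. A local estimate then turns this bound into convergence at infinity.

For maps, the Caccioppoli inequality cannot be derived from the equation, because the distance from $u$ to $\theta$ is not a subsolution where it is large. We derive it from minimality instead, by folding all of $N$ onto a small ball with moving center $\theta(x)$. Folding onto a fixed ball is the idea behind Jost's maximum principle \cite{Jo}. The resulting inequality is global and has no cut-off function, so the topology of $N$ plays no role in it. The auxiliary function $P$ in Section~\ref{sec_harm} goes back to \cite{ACM}.

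The paper is organized as follows. Section~\ref{sec_preli} collects facts about Cartan-Hadamard manifolds, minimizing maps, and Young functions. Section~\ref{sec_p} contains the Caccioppoli inequality and the proof of Theorem~\ref{thmp}. Theorem~\ref{thmharm} is proved in Section~\ref{sec_harm}.

\section{Preliminaries}\label{sec_preli}
\subsection{Cartan-Hadamard manifolds}
We identify $\partial_\infty M$ with the unit sphere $S\subset T_oM$. We write $\vartheta(x)=\exp_o^{-1}(x)/r(x)\in S$ and $B_k=B(o,k)$. A sequence $(x_j)$ converges to $\xi\in\partial_\infty M$ if and only if $r(x_j)\to\infty$ and $\vartheta(x_j)\to\xi$. Since $|d\vartheta|\le1/r$, the balls $B(x_j,2)$ then converge to $\xi$ as well.

Let $\zeta\in W^{1,p}(M)$ have compact support. If $p<n$, the Sobolev inequality
\begin{equation}\label{sob}
\norm{\zeta}_{np/(n-p)}\le C(n,p)\norm{\nabla\zeta}_p
\end{equation}
holds on every Cartan-Hadamard manifold \cite{HS}. We also use the weighted Poincar\'e inequality
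\begin{equation}\label{poinc}
\norm{\zeta/\rho}_p\le C\norm{\nabla\zeta}_p,
\end{equation}
with $\rho=1$ in case (A) and $\rho=r$ in case (B). To prove it, multiply $\Delta r\ge(n-1)a$, respectively $\diver(r^{1-p}\nabla r)\ge(n-p)r^{-p}$, by $|\zeta|^p$, integrate by parts, and apply H\"older's inequality.

\subsection{Jacobi equation}
Let $A(t)$ be the area of $\partial B(o,t)$.

\begin{lemma}\label{jac}
In case {\rm(A)} we have $|d\vartheta|\le Ce^{-ar}$ and $A(t)\le Ce^{(n-1)bt}$ for large $r$ and $t$. In case {\rm(B)}, for every $c'\in(0,c)$ and for large $r$ and $t$,
\[
|d\vartheta|\le\frac{C}{r(\log r)^{c'}},\qquad A(t)\le C\exp\bigl(2(n-1)(\log t)^{1+\varepsilon}\bigr).
\]
\end{lemma}

\begin{proof}
By Rauch's theorem, $|d\vartheta|\le1/j_1(r)$ and $A(t)\le Cj_2(t)^{n-1}$. Here $j_1$ and $j_2$ solve the Jacobi equation $j''=-kj$, $j(0)=0$, $j'(0)=1$, with $k$ the upper and the lower curvature bound, respectively. This settles (A). In case (B), the functions $g_1=t(\log t)^{c'}$ and $g_2=\exp(2(\log t)^{1+\varepsilon})$ satisfy
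\[
\frac{g_1''}{g_1}\le\frac{c}{t^2\log t},\qquad \frac{g_2''}{g_2}\ge\frac{(\log t)^{2\varepsilon}}{t^2}
\]
for large $t$. Sturm comparison gives $j_1\ge g_1/C$ and $j_2\le Cg_2$.
\end{proof}

\subsection{Minimizing maps}\label{subsec_min}
Scaling the metric of $N$ does not change the minimizing maps. We may therefore assume that $N$ has sectional curvatures at most $1$ and injectivity radius greater than $2$. Embed $N$ isometrically in $\R^L$, and let $\kappa\ge1$ bound its second fundamental form. We write $d_N$ for the intrinsic distance and $\Pi$ for the nearest point projection of a tubular neighborhood onto $N$. Fix $\ell_0>0$ so small that $3\ell_0\le e^{-4}$, $20\kappa\ell_0\le1$, and
\begin{equation}\label{chord}
d_N(y,y')>2\ell\ \Longrightarrow\ |y-y'|>1.9\,\ell\qquad(y,y'\in N,\ 0<\ell\le\ell_0).
\end{equation}

If $u$ is $p$-minimizing in $U$, its Euler-Lagrange equation gives
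\begin{equation}\label{EL}
\Bigl|\int_U|\nabla u|^{p-2}\langle\nabla u,\nabla\zeta\rangle\Bigr|\le\kappa\int_U|\zeta|\,|\nabla u|^p
\end{equation}
for all bounded $\zeta\in W^{1,p}_0(U;\R^L)$. Besides the partial regularity recalled in the introduction (\cite{SU1}, \cite{HL}, \cite{Lu1}), we use the following known results.

\begin{enumerate}
\item[(M1)] \emph{Compactness} (\cite{Lu1}, \cite{Lu2}). A sequence of $p$-minimizing maps in a ball, with locally bounded energies, has a subsequence that converges in $W^{1,p}_\loc$ to a $p$-minimizing map.

\item[(M2)] \emph{Small energy} (\cite{SU1}, \cite{HL}, \cite{Lu1}). Let $-b^2\le K\le0$. There are positive constants $\varepsilon_*,r_*,\alpha,C$, depending only on $n,p,b,N$, with the following property. If $u$ is $p$-minimizing in $B(x,1)$ and $\int_{B(x,1)}|\nabla u|^p\le\varepsilon_*$, then the $C^\alpha$ seminorm of $u$ in $B(x,r_*)$ is at most $C$. The constants do not depend on $x$ because there are harmonic coordinates of uniform size with uniform $C^1$ bounds on the metric \cite{JK}.

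\item[(M3)] \emph{Small image} (\cite{HKW}). A minimizing map with values in a ball of radius $1$ in $N$ is smooth.

\item[(M4)] \emph{Projection} (\cite[Lemma 6.1 and the proof of Theorem 6.2]{HL}). Let $N$ be simply connected, and let $\tilde u\in W^{1,2}(U;\R^L)$ take values in the convex hull of $N$. Then there is $v\in W^{1,2}(U;N)$ such that $v=\tilde u$ a.e.\ on $\{\tilde u\in N\}$ and
\[
\int_{\{\tilde u\notin N\}}|\nabla v|^2\le C(N)\int_{\{\tilde u\notin N\}}|\nabla\tilde u|^2 .
\]
\end{enumerate}
In (M4) one has $v=\Pi_a\circ\tilde u$, where the $\Pi_a$ are singular retractions onto $N$ with $\int|D\Pi_a(y)|^2\,da\le C(N)$ for all $y$. The parameter $a$ is chosen by Fubini's theorem, so the constant does not depend on the metric of $U$.

\subsection{Young functions}\label{subsec_young}
We use an explicit version of the Young pairs of \cite{Va} and \cite{CHR}. For $\beta\ge1$ put $\gamma=\beta/(2\beta+2)$ and
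\[
\varphi(t)=\exp(-2t^{-\beta}),\qquad G(t)=t^{-2\beta-2}\varphi(t),\qquad F(t)=\exp(-t^{-\gamma}),
\]
all three being $0$ at $t=0$. Note that $\gamma\to1/2$ as $\beta\to\infty$.

\begin{lemma}\label{young}
On $[0,1]$ the function $\varphi$ is increasing and convex, and $\varphi'+\varphi''\le CG$. Moreover,
\begin{equation}\label{youngineq}
G(t)\,y\le\lambda\varphi(t)+C\,yF(y/\lambda)
\end{equation}
for all $t\in[0,1]$, $y\ge0$, and $\lambda>0$, where $C=C(\beta)$.
\end{lemma}

\begin{proof}
The first claims follow from $\varphi'=2\beta t^{-\beta-1}\varphi$ and $\varphi''=(2\beta t^{-\beta}-\beta-1)\varphi'/t$. If $y\le\lambda t^{2\beta+2}$, then $G(t)y\le\lambda\varphi(t)$. Otherwise $t^{-\beta}>(y/\lambda)^{-\gamma}$, and so $G(t)\le C\exp(-t^{-\beta})\le CF(y/\lambda)$.
\end{proof}

\section{Dirichlet problem at infinity for $p$-harmonic maps}\label{sec_p}
\subsection{Caccioppoli inequalities}
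The next lemma replaces the choice of a test function in the scalar theory. Derivatives of piecewise smooth functions of one variable are taken to be $0$ at corners.

\begin{lemma}\label{fold}
Let $\chi\colon[0,\infty)\to[0,1]$ be nondecreasing, Lipschitz, and piecewise $C^1$. Suppose that $\chi=0$ on $[0,\ell]$ for some $\ell>0$ and that $\chi=1$ on $[e^{-4},\infty)$. Then there are a Lipschitz map $\Phi\colon N\times N\to N$ and positive constants $c_1,C$, depending only on $p$ and $\chi$, with the following properties.
\begin{enumerate}
\item[(a)] $\Phi(y_0,y)=y$ whenever $d_N(y_0,y)\le\ell$.
\item[(b)] If $u,\theta\in W^{1,p}(U;N)$, $w=d_N(u,\theta)$, and $v=\Phi(\theta,u)$, then a.e.\ in $U$
\begin{equation}\label{foldpt}
|\nabla v|^p\le\bigl(1-c_1\chi(w)^p\bigr)|\nabla u|^p+C\bigl(\chi(w)+w\chi'(w)\bigr)^p|\nabla\theta|^p .
\end{equation}
\end{enumerate}
If, in addition, $U$ is a ball, $u$ minimizes the $p$-energy in $U$, and $w\le\ell$ on $\partial U$ in the sense of traces, then
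\begin{equation}\label{caccio}
\int_U\chi(w)^p|\nabla u|^p\le\frac{C}{c_1}\int_U\bigl(\chi(w)+w\chi'(w)\bigr)^p|\nabla\theta|^p .
\end{equation}
\end{lemma}

\begin{proof}
Choose $c_0\in(0,1)$ with $c_0\,t(\chi^p)'(t)\le1/4$ for all $t$, and put
\[
\psi(t)=c_0\chi(t)^p+(1-c_0)\min\bigl\{1,(1+\tfrac14\log t)^+\bigr\}.
\]
Then $\psi$ is nondecreasing, $\psi=c_0\chi^p$ on $[0,e^{-4}]$, $\psi=1$ on $[1,\infty)$, and $t\psi'\le1/2$. The function $\mu(t)=t(1-\psi(t))$ satisfies
\begin{equation}\label{mu}
|\mu'|\le1-\psi/2,\qquad 1-\mu'=\psi+t\psi'.
\end{equation}
For $d=d_N(y_0,y)$ define
\[
\Phi(y_0,y)=\begin{cases}\exp_{y_0}\bigl((1-\psi(d))\exp_{y_0}^{-1}y\bigr),& d<2;\\ y_0,& d\ge1.\end{cases}
\]
The two definitions agree on the overlap, $\Phi$ is Lipschitz, and (a) holds.

We claim that, with $\psi$ and $\psi'$ evaluated at $w$,
\begin{equation}\label{foldlin}
|\nabla v|\le(1-\psi/2)|\nabla u|+2(\psi+w\psi')|\nabla\theta|\quad\text{a.e.}
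\end{equation}
This is clear on $\{\psi(w)=0\}$, where $v=u$, and on $\{w\ge1\}$, where $v=\theta$. At a.e.\ remaining point $x$ the chain rule applies. Let $\sigma\colon[0,w]\to N$ be the unit speed geodesic from $\theta(x)$ to $u(x)$, so that $v(x)=\sigma(\mu(w))$. For $e\in T_xM$ put $X=d\theta(e)$, $Y=du(e)$, and $V=dv(e)$. Split these vectors into components tangent and normal to $\sigma$.

The first variation formula gives $dw(e)=Y^\top-X^\top$. Hence
\[
V^\top=X^\top+\mu'(w)\,dw(e)=\mu'(w)Y^\top+(1-\mu'(w))X^\top .
\]
The normal component is $V^\perp=J(\mu(w))$, where $J$ is the normal Jacobi field along $\sigma$ with $J(0)=X^\perp$ and $J(w)=Y^\perp$. The curvature of $N$ is at most $1$, so $|J|''+|J|\ge0$ weakly. As $w<1<\pi$, it follows that
\[
|V^\perp|\le\frac{\sin\mu(w)}{\sin w}|Y^\perp|+\frac{\sin(w\psi)}{\sin w}|X^\perp|\le(1-\psi/2)|Y^\perp|+2\psi|X^\perp|.
\]
Here we used $\sin w-\sin\mu(w)\ge w\psi\cos1\ge\frac{\psi}{2}\sin w$ and $\sin w\ge w/2$. Now \eqref{foldlin} follows from \eqref{mu} and Minkowski's inequality, by letting $e$ run through an orthonormal basis.

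Where $\psi(w)>0$, convexity of $t\mapsto t^p$ turns \eqref{foldlin} into
\[
|\nabla v|^p\le\Bigl(1-\frac\psi2\Bigr)|\nabla u|^p+\frac{\psi}{2}\,4^p\Bigl(1+\frac{w\psi'}{\psi}\Bigr)^p|\nabla\theta|^p .
\]
We always have $\psi\ge c_0\chi^p$. For $w<e^{-4}$ we have $\psi(1+w\psi'/\psi)^p=c_0(\chi+pw\chi')^p$. For $w\ge e^{-4}$ the left side of this identity is at most $(1+1/c_0)^p$, while $\chi=1$. This proves \eqref{foldpt} with $c_1=c_0/2$.

Under the additional hypotheses, $v$ has the same trace as $u$ by (a). Thus $\int_U|\nabla u|^p\le\int_U|\nabla v|^p$, and \eqref{caccio} follows by integrating \eqref{foldpt}.
\end{proof}

Inequality \eqref{caccio} controls the energy where $u$ is far from $\theta$. The rest of the energy is controlled locally by the equation.

\begin{lemma}\label{locen}
Let $u$ be $p$-minimizing in $U$, let $\theta\in W^{1,p}(U;N)$, and let $0<\delta\le1/(4\kappa)$. Then for every Lipschitz function $\eta\ge0$ with compact support in $U$,
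\[
\int\eta^p|\nabla u|^p\le C\int_{\{|u-\theta|>\delta\}}\eta^p|\nabla u|^p+C\int\bigl(\eta^p|\nabla\theta|^p+\delta^p|\nabla\eta|^p\bigr),
\]
where $C=C(p)$.
\end{lemma}

\begin{proof}
Put $z=u-\theta$, $E=\{|z|>\delta\}$, and $\tau=\min\{1,(2-|z|/\delta)^+\}$. Use $\zeta=\eta^p\tau z$ in \eqref{EL}. We have $\kappa|\zeta|\le\eta^p\tau/2$, and $|z||\nabla\tau|\le2|\nabla z|$ with $\nabla\tau=0$ a.e.\ off $E$. Therefore
\begin{align*}
\frac12\int\eta^p\tau|\nabla u|^p&\le2\int_E\eta^p|\nabla u|^p+3\int\eta^p|\nabla u|^{p-1}|\nabla\theta|\\
&\quad+2p\delta\int\eta^{p-1}|\nabla u|^{p-1}|\nabla\eta|.
\end{align*}
Since $\tau=1$ off $E$, we may add $\frac12\int_E\eta^p|\nabla u|^p$ to both sides and conclude by Young's inequality.
\end{proof}

\subsection{From integral bounds to boundary values}\label{subsec_exh}
Call $\theta_0\in W^{1,p}_\loc(M;N)$ an \emph{extension} of $f$ if it is continuous in $M\setminus\{o\}$ and $\theta_0(x)\to f(\xi)$ as $x\to\xi\in\partial_\infty M$. Given an extension, the direct method provides for each integer $k\ge1$ a map $u_k$ that minimizes the $p$-energy in $B_k$ among maps with the boundary values of $\theta_0$. We set $u_k=\theta_0$ outside $B_k$.

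\begin{proposition}\label{limit}
Suppose that
\begin{equation}\label{star}
\sup_k\int_{\{|u_k-\theta_0|>\delta\}}\bigl(1+|\nabla u_k|^p\bigr)<\infty\quad\text{for every }\delta>0.
\end{equation}
Then there is a $p$-minimizing map $u\colon M\to N$ such that
\begin{equation}\label{starlim}
\int_{\{|u-\theta_0|>\delta\}}\bigl(1+|\nabla u|^p\bigr)<\infty\quad\text{for every }\delta>0.
\end{equation}
If the sectional curvatures of $M$ are bounded from below, then $u$ solves the asymptotic Dirichlet problem with data $f$.
\end{proposition}

\begin{proof}
By \eqref{star} and Lemma~\ref{locen} with $\theta=\theta_0$, the energies of $u_k$ are bounded on every compact set. By (M1), a subsequence converges in $W^{1,p}_\loc$ to a $p$-minimizing map $u$. We may assume that the maps and their gradients converge a.e. Fatou's lemma then gives \eqref{starlim}.

Now let the curvature be bounded from below. Let $x_j\to\xi\in\partial_\infty M$, put $q=f(\xi)$, and let $\delta>0$ be small. For large $j$ we have $|\theta_0-q|\le\delta$ in $B(x_j,2)$. The set $E_j=B(x_j,2)\cap\{|u-q|>2\delta\}$ is then contained in $\{|u-\theta_0|>\delta\}$. These sets leave every compact set, so \eqref{starlim} gives
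\begin{equation}\label{Ej}
\int_{E_j}\bigl(1+|\nabla u|^p\bigr)\to0 .
\end{equation}
The volumes of the balls $B(x_j,2)$ are bounded. Lemma~\ref{locen}, with $\theta\equiv q$ and $2\delta$ in place of $\delta$, therefore yields
\[
\limsup_{j\to\infty}\int_{B(x_j,1)}|\nabla u|^p\le C\delta^p,
\]
where $C$ is independent of $\delta$. Thus (M2) applies in $B(x_j,1)$ for all large $j$.

If $|u(x_j)-q|>3\delta$ for infinitely many $j$, the H\"older bound would place a ball of fixed radius inside $E_j$ for these $j$. This contradicts \eqref{Ej}. Hence $u(x_j)\to q$. Finally, every unbounded sequence in $M$ has a subsequence converging to a point of $\partial_\infty M$. So the argument also shows that $u$ is continuous outside a compact set.
\end{proof}

\subsection{Solving the asymptotic Dirichlet problem}
\begin{proof}[Proof of Theorem~\ref{thmp}]
If $p\ge n$, a solution is continuous on the closed ball $\bar M$, and so $f$ must be null-homotopic. It remains to prove existence.

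Mollifying $f$ and composing with $\Pi$, we obtain a smooth family of maps $f_t\colon S\to N$, $t\ge1$, that converges uniformly to $f$ as $t\to\infty$. Put $\theta_0(x)=f_{r(x)}(\vartheta(x))$ for $r(x)\ge1$. If $p<n$, put $\theta_0=f_1\circ\vartheta$ in $B_1$; this map is in $W^{1,p}(B_1;N)$. If $p\ge n$, then $f_1$ is null-homotopic, and we extend $\theta_0$ to $B_1$ as a Lipschitz map. In both cases $\theta_0$ is an extension of $f$. The curvature is bounded from below, so by Proposition~\ref{limit} it suffices to prove \eqref{star}.

Fix $\ell\in(0,\ell_0]$. Let $\theta=\theta_0$ in $B_T$ and $\theta=f_T\circ\vartheta$ outside $B_T$, with $T$ so large that $d_N(\theta,\theta_0)\le\ell$ everywhere. Then
\begin{equation}\label{gradtheta}
|\nabla\theta|\le C|d\vartheta|\quad\text{outside }B_T .
\end{equation}
In case (A) take $\beta=1$. In case (B), use $c>2+2\varepsilon$ to choose $c'<c$ and $\beta\ge1$ with
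\begin{equation}\label{choice}
c'\gamma>1+\varepsilon.
\end{equation}
Let $\varphi,G,F$ be as in \ref{subsec_young}. From now on, constants may depend on all these choices but not on $k$.

Write $u=u_k$, $w=d_N(u,\theta)$, and $h=h_\ell(w)$, where $h_\ell(t)=\min\{1,(t/\ell-1)^+\}$. Outside $B_k$ we have $w\le\ell$, and so $\varphi(h)\in W^{1,p}_0(B_k)$. By Lemma~\ref{young}, the function $\chi=(\varphi'\circ h_\ell)/\varphi'(1)$ is admissible in Lemma~\ref{fold} and satisfies $\chi(w)+w\chi'(w)\le CG(h)$. Thus \eqref{caccio} gives
\[
\norm{\varphi'(h)\nabla u}_p\le C\norm{G(h)\nabla\theta}_p .
\]
Next, $|\nabla\varphi(h)|\le\ell^{-1}\varphi'(h)(|\nabla u|+|\nabla\theta|)$ and $\varphi'\le CG$. Together with \eqref{poinc} this yields
\begin{equation}\label{three}
\norm{\varphi(h)/\rho}_p+\norm{\nabla\varphi(h)}_p+\norm{\varphi'(h)\nabla u}_p\le C_1\norm{G(h)\nabla\theta}_p .
\end{equation}
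Apply \eqref{youngineq} with $y=\rho|\nabla\theta|$ and $\lambda=1/(2C_1)$, and divide by $\rho$:
\[
G(h)|\nabla\theta|\le\lambda\frac{\varphi(h)}{\rho}+C|\nabla\theta|\,F\Bigl(\frac{\rho|\nabla\theta|}{\lambda}\Bigr).
\]
The norm $\norm{\varphi(h)/\rho}_p$ is finite, so its contribution can be absorbed in \eqref{three}. We arrive at
\begin{equation}\label{mainest}
\int_M\Bigl(\frac{\varphi(h)^p}{\rho^p}+|\nabla\varphi(h)|^p+\varphi'(h)^p|\nabla u|^p\Bigr)\le C\int_M|\nabla\theta|^pF\Bigl(\frac{\rho|\nabla\theta|}{\lambda}\Bigr)^p .
\end{equation}

The right side does not depend on $k$, and we check that it is finite. Over a compact set this follows from $F\le1$. Near infinity we use \eqref{gradtheta} and Lemma~\ref{jac}. For some $c_2>0$, the integral over $\partial B(o,t)$ is at most
\[
C\exp\bigl(-c_2e^{a\gamma t}+(n-1)bt\bigr)
\]
in case (A), and at most
\[
C\exp\bigl(-c_2(\log t)^{c'\gamma}+2(n-1)(\log t)^{1+\varepsilon}\bigr)
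\]
in case (B). Both expressions are integrable in $t$, the second one by \eqref{choice}.

On $\{|u_k-\theta_0|>3\ell\}$ we have $w>2\ell$, and so $h=1$. By \eqref{mainest}, the energy of $u_k$ on this set is bounded independently of $k$. The volume of the set is bounded as well. In case (A) this follows from the first term in \eqref{mainest}. In case (B) it follows from the second term and \eqref{sob}. Since $\ell$ is arbitrarily small, \eqref{star} holds.
\end{proof}

\section{Dirichlet problem at infinity for harmonic maps}\label{sec_harm}
Throughout this section $p=2$ and $n\ge3$. We follow the same scheme, with two changes. The weight in the Poincar\'e inequality is now built from harmonic functions instead of curvature bounds. For simply connected targets, (M2) is replaced by an iteration that uses only the Sobolev inequality.

\subsection{A Caccioppoli inequality near a harmonic function}
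Let $U$ be a ball. Let $H$ and $P$ be smooth in a neighborhood of $\bar U$, with values in $\R^L$ and $[0,\infty)$ respectively, and suppose that
\begin{equation}\label{HP}
\Delta H=0,\qquad\Delta P=-2|\nabla H|^2 .
\end{equation}
For a map $u$ that minimizes the energy in $U$, put
\[
z=u-H,\qquad g=|z|^2-P/2 .
\]
Fix $\ell\in(0,\ell_0]$, and for $s\in[\ell^2,2\ell^2]$ let $\tau_s(t)=\min\{1,(t-s)^+/\ell^2\}$.

\begin{lemma}\label{tent}
Let $\eta\colon\bar U\to[0,1]$ be Lipschitz. Suppose that $P\le\ell^2$ where $\eta>0$ and that $\eta\tau_s(g)\in W^{1,2}_0(U)$. Then
\begin{align*}
&\int\eta^2|\nabla\tau_s(g)|^2+\int_{\{g>3\ell^2\}}\eta^2|\nabla z|^2\\
&\qquad\le C\int_{\{g>16\ell^2\}}\eta^2\bigl(|\nabla z|^2+|\nabla P|^2\bigr)+C\int_{\{g>s\}}\bigl(|\nabla\eta|^2+|\nabla\eta||\nabla P|\bigr),
\end{align*}
where $C$ depends only on $\ell$.
\end{lemma}

\begin{proof}
Let $\tau(t)=\min\{\tau_s(t),(17-t/\ell^2)^+\}$ and $\sigma=\eta^2\tau(g)\in W^{1,2}_0(U)$. Where $\sigma>0$ we have $|z|\le5\ell\le1/(4\kappa)$. Consequently, on that set,
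\[
\kappa|z||\nabla u|^2\le\tfrac12\bigl(|\nabla z|^2+|\nabla H|^2\bigr),\qquad|\nabla g|\le|\nabla z|+|\nabla P| .
\]
Use $\zeta=\sigma z$ in \eqref{EL}. Since $H$ is harmonic, we get
\[
\int\sigma|\nabla z|^2+\frac12\int\langle\nabla|z|^2,\nabla\sigma\rangle\le\frac12\int\sigma\bigl(|\nabla z|^2+|\nabla H|^2\bigr).
\]
By \eqref{HP}, $\int\sigma|\nabla H|^2=\frac12\int\langle\nabla P,\nabla\sigma\rangle$. Hence
\[
\int\sigma|\nabla z|^2+\int\langle\nabla g,\nabla\sigma\rangle\le0 .
\]
Expanding $\nabla\sigma$, we obtain
\begin{align*}
\int\eta^2\tau(g)|\nabla z|^2+\ell^2\int\eta^2|\nabla\tau_s(g)|^2&\le\ell^{-2}\int_{\{16\ell^2<g<17\ell^2\}}\eta^2\bigl(|\nabla z|+|\nabla P|\bigr)^2\\
&\quad+2\int\eta\,\tau(g)\bigl(|\nabla z|+|\nabla P|\bigr)|\nabla\eta| .
\end{align*}
Absorb $\nabla z$ in the last integral by Young's inequality. The claim follows because $\tau=1$ on $[3\ell^2,16\ell^2]$ and $\tau=0$ below $s$.
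\end{proof}

In the rest of the section, $\chi$ denotes the function that is $0$ on $[0,2\ell]$, equal to $1$ on $[3\ell,\infty)$, and affine in between. It is admissible in Lemma~\ref{fold}, with $2\ell$ in place of $\ell$.

\subsection{A pointwise estimate without lower curvature bounds}
\begin{lemma}\label{degiorgi}
Let $N$ be simply connected and let $\ell\in(0,\ell_0]$. There is $\varepsilon_0=\varepsilon_0(\ell,n,N)>0$ with the following property. If $u\colon M\to N$ is minimizing, $q\in N$, and
\[
\vol\bigl(B(x,2)\cap\{|u-q|>\ell\}\bigr)\le\varepsilon_0,
\]
then $d_N(u,q)\le2\ell$ a.e.\ in $B(x,1)$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{tent} with $H\equiv q$ and $P\equiv0$, so that $g=|u-q|^2$. Put $w=d_N(u,q)$. By \eqref{chord},
\begin{equation}\label{incl}
\{g>16\ell^2\}\subset\{w>3\ell\},\qquad\{w>2\ell\}\subset\{g>3\ell^2\}.
\end{equation}
For $t\in[1,2]$ and $s\in[\ell^2,2\ell^2]$ write $D_t=B(x,t)$ and
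\[
e(t)=\int_{D_t\cap\{g>16\ell^2\}}|\nabla u|^2,\qquad m(s,t)=\vol\bigl(D_t\cap\{g>s\}\bigr).
\]
Constants below depend only on $\ell$, $n$, and $N$.

Let $1\le t<t'\le2$ and $d=(t'-t)/3$. Take a cut-off function $\eta$ that equals $1$ in $D_{t+d}$, vanishes outside $D_{t+2d}$, and satisfies $|\nabla\eta|\le1/d$. With $\Phi$ from Lemma~\ref{fold}, put
\[
\tilde u=(1-\eta)u+\eta\,\Phi(q,u).
\]
This map takes values in $N$ outside the set $E=(D_{t+2d}\setminus D_{t+d})\cap\{w>2\ell\}$. On $E$ we have $|\nabla\tilde u|\le|\nabla u|+C/d$ by \eqref{foldpt}.

Let $v$ be the map given by (M4). It equals $\Phi(q,u)$ in $D_{t+d}$ and equals $u$ outside $D_{t+d}\cup E$. Comparing the energies of $u$ and $v$ and using \eqref{foldpt}, we find
\[
c_1\int_{D_{t+d}}\chi(w)^2|\nabla u|^2\le\int_E|\nabla v|^2\le C\int_E\bigl(|\nabla u|^2+d^{-2}\bigr).
\]
By \eqref{incl}, the left side is at least $c_1e(t)$, and $E\subset\{g>3\ell^2\}$. To estimate the right side, apply Lemma~\ref{tent} with a cut-off function that equals $1$ on $D_{t+2d}\setminus D_{t+d}$ and vanishes outside $D_{t'}\setminus D_t$. The result is
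\[
e(t)\le C\bigl(e(t')-e(t)\bigr)+C(t'-t)^{-2}m(s,t').
\]
Hence $e(t)\le\frac{C}{C+1}e(t')+(t'-t)^{-2}m(s,t')$. The standard iteration lemma \cite[Lemma 6.1]{Gi} now gives
\begin{equation}\label{holefill}
e(t)\le C(t'-t)^{-2}m(s,t'),\qquad1\le t<t'\le2 .
\end{equation}

Next apply Lemma~\ref{tent} with a cut-off function $\eta$ that equals $1$ in $D_t$ and vanishes outside $D_{(t+t')/2}$. By \eqref{holefill},
\[
\int|\nabla(\eta\tau_s(g))|^2\le C(t'-t)^{-2}m(s,t').
\]
If $s<s'\le2\ell^2$, then $\tau_s(g)\ge(s'-s)/\ell^2$ on $\{g>s'\}$. So \eqref{sob} yields
\[
m(s',t)^{(n-2)/n}\le C(s'-s)^{-2}(t'-t)^{-2}m(s,t').
\]
The numbers $m_j=m\bigl((2-2^{-j})\ell^2,1+2^{-j}\bigr)$ therefore satisfy $m_{j+1}\le(C16^jm_j)^{n/(n-2)}$, and $m_0\le\varepsilon_0$. If $\varepsilon_0$ is small enough, then $m_j\to0$ by \cite[Lemma 7.1]{Gi}. Thus $g\le2\ell^2$ a.e.\ in $B(x,1)$, and \eqref{incl} completes the proof.
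\end{proof}

\subsection{Solving the Dirichlet problem for maps}
\begin{proof}[Proof of Theorem~\ref{thmharm}, {\rm(i)}$\Rightarrow${\rm(ii)}]
Let $H\colon\bar M\to\R^L$ and $Q\colon\bar M\to\R$ be the harmonic extensions of $f$ and $|f|^2$, and put $P=Q-|H|^2$. Then \eqref{HP} holds in $M$ and $P=0$ on $\partial_\infty M$. By the maximum principle, $P\ge0$.

We first prove a weighted Poincar\'e inequality. Let $0<\varepsilon\le1$. Let $\zeta\in W^{1,2}(M)$ have compact support, and suppose that $P\le\varepsilon$ where $\zeta\ne0$. Multiply the second equation in \eqref{HP} by $(2\varepsilon-P)\zeta^2$ and integrate by parts:
\begin{align*}
2\varepsilon\int|\nabla H|^2\zeta^2+\int|\nabla P|^2\zeta^2&\le4\varepsilon\int|\zeta||\nabla P||\nabla\zeta|\\
&\le\frac12\int|\nabla P|^2\zeta^2+8\varepsilon^2\int|\nabla\zeta|^2 .
\end{align*}
It follows that
\begin{equation}\label{poincH}
\int\bigl(|\nabla H|^2+|\nabla P|^2\bigr)\zeta^2\le20\,\varepsilon\int|\nabla\zeta|^2 .
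\end{equation}

Since $\operatorname{dist}(H,N)\to0$ at infinity, there is $T$ such that $\theta_0=\Pi\circ H$ is defined outside $B_T$ and satisfies $|\nabla\theta_0|\le2|\nabla H|$ there. Extend $\theta_0$ to $B_T\setminus\{o\}$ so that it is constant on rays from $o$. As $n\ge3$, the map $\theta_0$ is an extension of $f$ in the sense of \ref{subsec_exh}. Let $u_k$ be the corresponding minimizers. We shall prove \eqref{star}.

Fix $\ell\in(0,\ell_0]$, and let $\varepsilon\in(0,\ell^2]$ be a number to be chosen later. Take $R>T$ such that
\[
P\le\varepsilon\quad\text{and}\quad|\theta_0-H|\le\ell/10\qquad\text{outside }B_R .
\]
Let $\eta=\min\{1,(r-R)^+\}$ and $k>R+1$. Below, $C_\ell$ denotes constants depending only on $\ell$, and $C_R$ denotes constants independent of $k$. Write $u=u_k$ and $w=d_N(u,\theta_0)$, and define $z$ and $g$ as in Lemma~\ref{tent}. Put
\[
\zeta=\eta\,\tau_{\ell^2}(g).
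\]
Outside $B_k$ we have $|z|\le\ell/10$, and so $\zeta\in W^{1,2}_0(B_k)$. Outside $B_R$, by \eqref{chord},
\begin{equation}\label{incl2}
w>2\ell\ \Longrightarrow\ g>2\ell^2,\qquad\quad g>16\ell^2\ \Longrightarrow\ w>3\ell .
\end{equation}
In particular, $\zeta=1$ on $\{w>2\ell\}\setminus B_{R+1}$. The Caccioppoli inequality \eqref{caccio} with $\theta=\theta_0$ now gives
\begin{equation}\label{high}
\int_{\{w>3\ell\}}|\nabla u|^2\le C_\ell\int_{\{w>2\ell\}}|\nabla\theta_0|^2\le C_R+C_\ell\int|\nabla H|^2\zeta^2 .
\end{equation}
On $\{g>16\ell^2\}$ we have $\eta=\zeta$. Lemma~\ref{tent} with $s=\ell^2$, followed by \eqref{incl2}, \eqref{high}, and \eqref{poincH}, therefore yields
\begin{align*}
\int|\nabla\zeta|^2&\le C_R+C_\ell\int_{\{g>16\ell^2\}}\eta^2\bigl(|\nabla u|^2+|\nabla H|^2+|\nabla P|^2\bigr)\\
&\le C_R+C_\ell\int\bigl(|\nabla H|^2+|\nabla P|^2\bigr)\zeta^2\le C_R+20\,\varepsilon\,C_\ell\int|\nabla\zeta|^2 .
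\end{align*}
The last constant $C_\ell$ does not depend on $\varepsilon$ or $R$. We choose $\varepsilon$ with $20\,\varepsilon\,C_\ell\le1/2$ and conclude that $\int|\nabla\zeta|^2$ is bounded independently of $k$.

By \eqref{high} and \eqref{poincH}, the energy of $u_k$ on $\{w>3\ell\}$ is then bounded. By \eqref{sob}, so is the volume of this set. The set contains $\{|u_k-\theta_0|>3\ell\}$, and $\ell$ is arbitrarily small. This proves \eqref{star}.

Let $u$ be the minimizing map given by Proposition~\ref{limit}. If the curvature of $M$ is bounded from below, $u$ is a solution and we are done. Suppose instead that $N$ is simply connected. Let $x_j\to\xi\in\partial_\infty M$, $q=f(\xi)$, and $\ell\in(0,\ell_0]$. For large $j$ we have $|\theta_0-q|\le\ell/2$ in $B(x_j,2)$. Hence \eqref{starlim} implies
\[
\vol\bigl(B(x_j,2)\cap\{|u-q|>\ell\}\bigr)\to0 .
\]
By Lemma~\ref{degiorgi}, $d_N(u,q)\le2\ell$ a.e.\ in $B(x_j,1)$ for large $j$. By (M3), $u$ is smooth in these balls. As in the proof of Proposition~\ref{limit}, we conclude that $u$ is smooth outside a compact set and tends to $f$ at infinity.
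\end{proof}

\subsection{From maps to functions}
\begin{proof}[Proof of Theorem~\ref{thmharm}, {\rm(ii)}$\Rightarrow${\rm(i)}]
Let $\phi\in C(\partial_\infty M)$; we may assume that $|\phi|\le1$. Let $h_k$ be the harmonic function in $B_k$ with boundary values $\phi\circ\vartheta$. A subsequence converges locally uniformly to a harmonic function $h$. We show that $h$ tends to $\phi$ at infinity.

Fix a unit speed geodesic $\sigma$ in $N$, and put $q=\sigma(0)$ and $e=\sigma'(0)\in\R^L$. For $\ell\in(0,\ell_0]$ let $u$ be a solution with data $f=\sigma(\ell\phi)$, and put $w=d_N(u,q)$. For large $k$ we have $w\le2\ell$ on $\partial B_k$. Inequality \eqref{caccio} with $\theta\equiv q$ shows that $\nabla u=0$ a.e.\ on $B_k\cap\{w>2\ell\}$. So $(w-2\ell)^+$ is constant in $B_k$, and hence zero. Thus $w\le2\ell$ in $M$, and $u$ is smooth by (M3).

From $|\Delta u|\le\kappa|\nabla u|^2$ and $4\kappa\ell\le1$ we get $\Delta|u-q|^2\ge|\nabla u|^2$. Define
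\[
v_\pm=\ell^{-1}\bigl(\langle u-q,e\rangle\pm\kappa|u-q|^2\bigr).
\]
Then $v_+$ is subharmonic and $v_-$ is superharmonic. Both extend continuously to $\partial_\infty M$, where $|v_\pm-\phi|\le C\ell$ with $C=C(N)$. By the maximum principle,
\[
v_+-2C\ell\le h_k\le v_-+2C\ell\quad\text{in }B_k
\]
for large $k$, and the same inequalities hold for $h$ in $M$. Consequently
\[
\limsup_{x\to\xi}|h(x)-\phi(\xi)|\le3C\ell\quad\text{for every }\xi\in\partial_\infty M.
\]
The function $h$ does not depend on $\ell$, so letting $\ell\to0$ finishes the proof.
\end{proof}

\end{document}
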